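\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.2cm,2.2cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\title{\textsc{Cheeger constants of hyperbolic surfaces\\ and straightened nodal lines}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Budzinski, Curien and Petri showed that a closed hyperbolic surface of large genus has Cheeger constant at most $2/\pi+o(1)\approx 0.637$. We lower this bound to $0.338$, with no assumption on the surface. We cut along the nodal lines of a Gaussian field, shortened by a nonlinear correction. A comparison argument based on Slepian's inequality reduces the problem on an arbitrary surface to a single computation in the hyperbolic plane.
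\end{abstract}

\section{Introduction}

For a subset $A$ of a closed hyperbolic surface $\cS$, write $|A|$ for its area and $|\partial A|$ for its perimeter. We study the \emph{Cheeger constant}
\[ h(\cS)=\inf\left\{\frac{|\partial A|}{|A|}\ :\ 0<|A|\leq \frac{|\cS|}{2}\right\} \]
as $\cS$ ranges over the moduli space $\mathcal M_g$ of closed hyperbolic surfaces of genus $g$.

\begin{theorem}\label{thm:main}
We have
\[ \limsup_{g\to\infty}\ \sup_{\cS\in\mathcal M_g} h(\cS)\ \leq\ \frac{0.9557}{2\sqrt2}\ <\ 0.338. \]
\end{theorem}

The best published bound that we know of is $2/\pi$, due to Budzinski, Curien and Petri \cite{BCP}; see also the survey \cite{MN}. Shen and Wu \cite{SW} asked whether $2/\pi$ can be replaced by $1/2$, a value suggested by the work of Brooks and \.Zuk \cite{BZ}, and they obtained $3/(2\pi)\approx0.477$ for random Bely\u{\i} surfaces. Theorem \ref{thm:main} answers their question and goes below both values on every surface of large genus. We do not determine the optimal constant, and we do not expect ours to be sharp. By a theorem of Mirzakhani \cite{Mir}, the optimal constant is at least $\frac{\log 2}{\pi+\log 2}\approx0.18$.

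\section{Context and sketch of proof}

The proof in \cite{BCP} colors the cells of a sparse Poisson--Voronoi tessellation independently, in the spirit of arguments of Bollob\'as and Alon for graphs. Our starting point is a different construction, which also comes from graph theory.

\subsection{Warm-up: waves on graphs}

The $d$-regular tree carries invariant Gaussian eigenfunctions, called Gaussian waves. Cs\'oka, Gerencs\'er, Harangi and Vir\'ag \cite{CGHV} approximated them by local averages of independent variables, which can be copied onto any graph of large girth. Lyons \cite{Lyons} used the sign of the wave at the edge of the spectrum to bisect such graphs. The resulting cut is not locally optimal, and Lichev and Mitsche \cite{LM} improved it for cubic graphs by local modifications. We follow the same two steps in the hyperbolic plane. We then need a further argument, because our surfaces may have short loops everywhere.

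\subsection{Straightening nodal lines in the hyperbolic plane}

Let $f$ be the invariant Gaussian field of variance $1$ on $\H$ satisfying $\Delta f=-f/4$ (see \cite{GP} for hyperbolic random waves). Its derivative in any direction has standard deviation
\[ s=\frac1{2\sqrt2}, \]
and by the Kac--Rice formula its zero set has length $s/2$ per unit area. The direct analog of Lyons's cut therefore leads to the constant $s\approx0.354$.

Nodal lines are not geodesics, so they can be shortened. We replace $f$ by $f-sT$, where $T$ is an explicit function of the gradient and Hessian of $f$, which pushes each nodal line towards the inside of its bends. This saves more than $5\%$ of the length.

\subsection{Hyperbolic surfaces}

On a closed surface $\cS$ there is a natural substitute for $f$, but short loops change the law of its derivatives. What survives is an inequality: the field on $\cS$ is more correlated than the field on any cover of $\cS$. By Slepian's inequality, larger correlations decrease the expectation of a \emph{submodular} functional, and the least perimeter of a set with prescribed boundary values is a submodular function of those values. So we do not apply the correction $T$ on $\cS$. We solve a least perimeter problem there, and use $T$ only to build a competitor on a cover of large injectivity radius. For graphs, a related comparison with covers was proved by Ruozzi \cite{Ruozzi}.

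The difficulty is that a minimizer need not have half of the area, even when the law of the data is symmetric. We therefore split $\cS$ into two parts by the sign of an independent field $w$, prescribe the sign of $f$ along $\{w=0\}$, and minimize in each part separately. By symmetry and concentration, if one part has a near-minimizer with some excess of area, then the other part has one with the opposite excess. Gluing the two gives a bisection. In exchange, the correction $T$ must be switched off along $\{w=0\}$, which costs about a fifth of the saving.

\section{Proof}

\subsection{Preliminaries}

\paragraph{Perimeter.} We work with sets of finite perimeter, which does not change $h(\cS)$. For a function $u$ of bounded variation, $|\nabla u|$ denotes its total variation measure, so that $|\partial A|=\int|\nabla\one_A|$. We use the coarea formula, the lower semicontinuity of the total variation, and the inequality of measures
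\begin{equation}\label{eq:submod}
|\nabla \one_{A\cup A'}|+|\nabla \one_{A\cap A'}|\leq|\nabla \one_{A}|+|\nabla \one_{A'}|,
\end{equation}
for which we refer to \cite{AFP}. The ball of radius $\rho$ around $x$ is $B_\rho(x)$, and $\varphi$ is the standard Gaussian density.

\paragraph{Gaussian fields on surfaces.} A \emph{kernel} is a smooth function $k(x,y)\geq0$ on $\H^2=\H\times\H$ which depends only on $d(x,y)$, vanishes when $d(x,y)$ exceeds some $L$, and satisfies $\int_\H k(x,y)^2\,\dd y=1$. Put $s_k^2=\int_\H(\partial_ek(x,y))^2\,\dd y$, where $e$ is any unit vector at $x$. For $\cS=\Gamma\backslash\H$, define
\[ k_\cS(x,y)=\Big(\sum_{\gamma\in\Gamma}k(\tilde x,\gamma\tilde y)^2\Big)^{1/2},\qquad f_\cS(x)=\int_\cS k_\cS(x,y)\,W(\dd y), \]
where $\tilde x,\tilde y$ are lifts and $W$ is a white noise on $\cS$. This way of pushing a function down is familiar from the spectral theory of coverings, see \cite{BMP}. Taking $\Gamma$ trivial defines a smooth field $f_\H$.

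Let $\cS$ be closed. The function $k_\cS$ is Lipschitz, so $f_\cS$ has a continuous version lying in every Sobolev space $W^{1,p}$ with $p<\infty$. It has the following properties.
\begin{itemize}
\item[(G1)] The variable $f_\cS(x)$ is standard Gaussian and depends only on the noise in $B_L(x)$. For almost every $x$, the Gaussian vector $\nabla f_\cS(x)$ is independent of $f_\cS(x)$ and has covariance at most $s_k^2\,\mathrm{Id}$.
\item[(G2)] If $\pi:\cS'\to\cS$ is a finite cover, then $\E[f_\cS(\pi x)f_\cS(\pi x')]\geq\E[f_{\cS'}(x)f_{\cS'}(x')]$ for all $x,x'\in\cS'$.
\item[(G3)] If the injectivity radius of $\cS$ exceeds $L+1$, then on each unit ball $f_\cS$ has the law of $f_\H$.
\end{itemize}
For (G1), differentiate $\int k_\cS(x,y)^2\,\dd y=1$ and use $(\partial_ek_\cS)^2\leq\sum_\gamma(\partial_ek)^2$. Property (G2) follows from $k_\cS(\pi x,y)^2=\sum_{z\in\pi^{-1}(y)}k_{\cS'}(x,z)^2$ and the Cauchy--Schwarz inequality. Property (G3) is immediate.

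\paragraph{The least perimeter problem.} Fix $0<\delta<1/4$ and a smooth nondecreasing function $\eta:\mathbb R\to[0,1]$ with $\eta(y)+\eta(-y)=1$ and $\eta=0$ on $(-\infty,-\delta]$. For a Borel set $\Omega\subset\cS$ and a continuous function $b:\cS\to[0,1]$ in $W^{1,1}$, put
\[ \cost(A;\Omega,b)=\int_\cS b\,|\nabla\one_A|+\int_{A\triangle\Omega}|\nabla b|,\qquad J(\Omega,b)=\inf_A\cost(A;\Omega,b). \]
With $f$ and $w$ two independent copies of $f_\cS$, we set
\[ J_\cS=J\big(\{f>0\},\eta(w)\big). \]
Roughly speaking, the cost counts the perimeter of $A$ inside $\{w>0\}$, plus the length of the part of $\{w=0\}$ on which $A$ disagrees with $\{f>0\}$.

\subsection{Area estimate}

The definition of $J_\cS$ contains no constraint on the area. We first show that it controls the Cheeger constant all the same.

\begin{lemma}[Area estimate]\label{lem:area}
Fix $k$, $\delta$ and $\eta$. As $g\to\infty$, uniformly in $\cS\in\mathcal M_g$,
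\[ h(\cS)\leq\frac4{1-2\delta}\cdot\frac{\E[J_\cS]}{|\cS|}+o(1). \]
\end{lemma}

\begin{proof}
Implicit constants depend only on $k$ and $\eta$. Write $\Omega=\{f>0\}$ and $b=\eta(w)$. Taking $A=\emptyset$ shows that $\E[J_\cS]=O(|\cS|)$. For $|v|\leq|\cS|/2$, let
\[ X(v)=\inf_A\left\{\cost(A;\Omega,b)+\Big|\int_\cS b\,(\one_A-\tfrac12)-v\Big|\right\}. \]
The function $X$ is $1$-Lipschitz and its infimum is $J_\cS$.

\emph{Concentration.} We claim that $X(v)$ and $J_\cS$ have variance $O(|\cS|)$. Take a maximal $1$-separated set $(x_i)$ and a Borel partition of $\cS$ into cells $Q_i\subset B_1(x_i)$, and put $D_i=B_{L+2}(x_i)$. Resample both white noises on $Q_i$, and mark the resulting objects with a hat. The fields are unchanged outside $B_{L+1}(x_i)$. By the coarea formula there is $\rho\in(L+1,L+2)$ with $|\partial B_\rho(x_i)|\leq|D_i|$. Given a competitor $A$ for one pair of fields, use $A\setminus B_\rho(x_i)$ for the other pair. This gives
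\[ |\widehat X(v)-X(v)|\leq2|D_i|+\int_{D_i}\big(|\nabla b|+|\nabla\widehat b|\big), \]
and the same bound for $J_\cS$. By (G1), the right-hand side has second moment $O(|D_i|^2)$. The areas $|D_i|$ are bounded, and the $D_i$ have bounded overlap by the Bishop--Gromov inequality. Hence $\sum_i|D_i|^2=O(|\cS|)$, and the Efron--Stein inequality proves the claim.

\emph{Choice of $v$.} Let $v$ run over a grid of $O(|\cS|^{1/4})$ points with spacing $|\cS|^{3/4}$. By the claim,
\[ \min_v\E[X(v)]\leq\E\big[\min_vX(v)\big]+O(|\cS|^{3/4})\leq\E[J_\cS]+O(|\cS|^{3/4}). \]
Fix a deterministic $v$ attaining the minimum on the left. With probability tending to $1$, both $X(v)$ and $J_\cS$ are within $|\cS|^{4/5}$ of $\E[J_\cS]$. On this event, a near-minimizer $A_1$ for $X(v)$ satisfies
\[ \cost(A_1;\Omega,b)\leq\E[J_\cS]+o(|\cS|),\qquad\int b\,(\one_{A_1}-\tfrac12)=v+o(|\cS|), \]
where the second estimate holds because the cost of $A_1$ is at least $J_\cS$. The pair $(-f,-w)$ has the same law as $(f,w)$, so the same conclusion holds for it, with the same $v$. Passing to the complement, we obtain a set $A_2$ with
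\[ \cost(A_2;\Omega,1-b)\leq\E[J_\cS]+o(|\cS|),\qquad\int(1-b)(\one_{A_2}-\tfrac12)=-v+o(|\cS|). \]
Also, by (G1) the area of $\{|w|<\delta\}$ has mean at most $2\varphi(0)\delta|\cS|$ and variance $O(|\cS|)$. It is therefore at most $\delta|\cS|$ with probability tending to $1$. Fix a realization with all these properties.

\emph{Gluing.} The function $u=b\one_{A_1}+(1-b)\one_{A_2}$ has integral $|\cS|/2+o(|\cS|)$. Since $A_1\triangle A_2$ is contained in $(A_1\triangle\Omega)\cup(A_2\triangle\Omega)$,
\[ \int|\nabla u|\leq\int b\,|\nabla\one_{A_1}|+\int(1-b)|\nabla\one_{A_2}|+\int_{A_1\triangle A_2}|\nabla b|\leq2\E[J_\cS]+o(|\cS|). \]
By the coarea formula, some set $\{u>t\}$ with $0<t<1$ has perimeter at most $\int|\nabla u|$. Outside $\{|w|<\delta\}$ the function $u$ takes only the values $0$ and $1$. So this set and its complement both have area at least $(\frac12-\delta-o(1))|\cS|$, and the lemma follows.
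\end{proof}

\subsection{Comparison with a cover}

\begin{lemma}[Comparison]\label{lem:cover}
Let $\pi:\cS'\to\cS$ be a finite cover, and let $b:\cS\to[0,1]$ be a deterministic continuous function in $W^{1,1}$. Then
\[ \frac{\E\big[J(\{f_\cS>0\},b)\big]}{|\cS|}\leq\frac{\E\big[J(\{f_{\cS'}>0\},b\circ\pi)\big]}{|\cS'|}. \]
\end{lemma}

\begin{proof}
Write $J'=J(\,\cdot\,,b\circ\pi)$. Given $A'\subset\cS'$, let $u:\cS\to[0,1]$ be the average of $\one_{A'}$ over the fibers of $\pi$. For every $\Omega\subset\cS$, the coarea formula and the triangle inequality give
\[ \int_0^1\cost(\{u>t\};\Omega,b)\,\dd t=\int b\,|\nabla u|+\int|u-\one_\Omega|\,|\nabla b|\leq\frac{\cost(A';\pi^{-1}\Omega,b\circ\pi)}{\deg\pi}. \]
Thus $J(\Omega,b)\leq J'(\pi^{-1}\Omega)/\deg\pi$, and it remains to prove
\begin{equation}\label{eq:slepian}
\E\big[J'(\{f_\cS\circ\pi>0\})\big]\leq\E\big[J'(\{f_{\cS'}>0\})\big].
\end{equation}

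By \eqref{eq:submod} for the first term of the cost, and a pointwise check for the second,
\[ \cost(A_1\cup A_2;\Omega_1\cup\Omega_2)+\cost(A_1\cap A_2;\Omega_1\cap\Omega_2)\leq\cost(A_1;\Omega_1)+\cost(A_2;\Omega_2), \]
where the weight $b\circ\pi$ is omitted. Hence $J'$ is submodular:
\[ J'(\Omega_1\cup\Omega_2)+J'(\Omega_1\cap\Omega_2)\leq J'(\Omega_1)+J'(\Omega_2). \]
Partition $\cS'$ into $n$ cells with marked points $x_1,\dots,x_n$. Restricting $J'$ to unions of cells gives a function on $\{0,1\}^n$. By submodularity, its multilinear extension $\bar J$ to $[0,1]^n$ has nonpositive mixed second derivatives. The same holds for $\Theta(y)=\bar J(\zeta(y_1),\dots,\zeta(y_n))$, where $\zeta(y)=\eta(y/\varepsilon)$.

Let $Y=(f_\cS(\pi x_i))_i$ and $Y'=(f_{\cS'}(x_i))_i$ be independent, with covariance matrices $C$ and $C'$. The Gaussian interpolation formula behind Slepian's inequality (see \cite[Section 3.3]{LT}) reads
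\[ \E[\Theta(Y)]-\E[\Theta(Y')]=\frac12\sum_{i,j}(C_{ij}-C'_{ij})\int_0^1\E\big[\partial_i\partial_j\Theta(\sqrt t\,Y+\sqrt{1-t}\,Y')\big]\,\dd t. \]
This is nonpositive, since $C_{ii}=C'_{ii}$ by (G1) and $C_{ij}\geq C'_{ij}$ by (G2). Let $\varepsilon\to0$, and then let the mesh of the partition tend to $0$. The fields are continuous and almost surely vanish only on a null set, and $|J'(\Omega_1)-J'(\Omega_2)|\leq\int_{\Omega_1\triangle\Omega_2}|\nabla(b\circ\pi)|$. So dominated convergence gives \eqref{eq:slepian}.
\end{proof}

\subsection{Perimeter estimate}

This subsection takes place in $\H$. Let $P(x,\omega)$ be the Poisson kernel, and let $W$ be a white noise on the circle at infinity with its uniform probability measure. The \emph{wave} is the smooth Gaussian field $\int\sqrt{P(x,\omega)}\,W(\dd\omega)$. Its covariance is the spherical function of eigenvalue $1/4$, so its law is invariant under isometries.

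We identify tangent planes with $\mathbb C$ by orthonormal frames. For any smooth function $f$, define complex numbers $a_1,a_2$ by
\[ \nabla f=s\,a_1,\qquad\operatorname{Hess}f(e,e)-\tfrac12\Delta f=\tfrac34s\Re(\bar e^{\,2}a_2)\quad\text{for }|e|=1. \]
The following quantities do not depend on the frame:
\[ R=|a_1|^2+|a_2|^2,\qquad\tau=\Re(a_1^2\bar a_2),\qquad T=\tau\,G(R),\quad\text{where }G(R)=\frac23\cdot\frac{1-\ee^{-R/2}}R. \]
Let $\chi$ be the even Lipschitz function which vanishes on $[-\delta,\delta]$ and satisfies $\chi(\delta+y)=1-(1-2y)_+^2$ for $y\geq0$. Given a second function $w$, our corrected field is
\begin{equation}\label{eq:F}
F=f-s\,\chi(w)\,T.
\end{equation}
For a random variable $U$, we use the Kac--Rice notation $K_F[U]=\lim_{\varepsilon\to0}\frac1{2\varepsilon}\E[U\one_{|F|<\varepsilon}]$, where all fields are evaluated at one fixed point.

\begin{proposition}[Perimeter estimate]\label{prop:perimeter}
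If $f$ and $w$ are independent waves, then
\[ K_F\big[|\nabla F|\big]\leq(0.9557+\delta)\,\frac s2. \]
\end{proposition}

We need two lemmas. A \emph{standard planar Gaussian} is a complex random variable whose real and imaginary parts are independent standard Gaussians.

\paragraph{Derivatives of the wave.}

\begin{lemma}\label{lem:jets}
Let $f$ be the wave. At each point there is a variable $a_3$ such that $a_1,a_2,a_3$ are standard planar Gaussians, $f,a_1,a_2,a_3$ are independent, and
\begin{align*}
\nabla\tau&=\big(\tfrac32|a_2|^2-\tfrac34|a_1|^2\big)a_1-2sf\,\bar a_1a_2+\tfrac54\bar a_1^2a_3,\\
\nabla R&=-2sf\,a_1+\tfrac52\bar a_2a_3.
\end{align*}
Moreover, with $r=|a_1|$ and $N=a_1/r$, we have $\dv N=-\frac1r\big(\frac{3\tau}{4r^2}+sf\big)$.
\end{lemma}

\begin{proof}
The vector $\xi=\nabla\log P(\cdot,\omega)$ is the unit vector pointing towards $\omega$. Since horocycles have curvature $1$, its covariant derivative is $\nabla_e\xi=\langle e,\xi\rangle\xi-e=(\bar e\xi^2-e)/2$. Also $\nabla_e\sqrt P=\sqrt P\,(\bar e\xi+e\bar\xi)/4$. Therefore
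\[ \nabla_e\big(\sqrt P\,\xi^n\big)=\sqrt P\,\Big(\frac{2n+1}4\,\bar e\,\xi^{n+1}-\frac{2n-1}4\,e\,\xi^{n-1}\Big). \]
Setting $a_n=\sqrt2\int\sqrt P\,\xi^n\,\dd W$, we get
\[ \nabla_ef=s\Re(\bar ea_1),\qquad\nabla_ea_1=\tfrac34\bar ea_2-sfe,\qquad\nabla_ea_2=\tfrac54\bar ea_3-\tfrac34ea_1. \]
In particular $a_1$ and $a_2$ agree with their earlier definition. The three stated formulas now follow from the product rule. Under the harmonic measure $P(x,\omega)\,\dd\omega$ the direction $\xi$ is uniform, so orthogonality of the trigonometric functions gives the joint law.
\end{proof}

\paragraph{The mean length of a noisy vector.}

\begin{lemma}\label{lem:rice}
Let $Z$ be a standard planar Gaussian, let $z\in\mathbb C\setminus\{0\}$, and let $\sigma^2=\sigma_1^2+\sigma_2^2$. Then
\[ \E|z+\sigma Z|\leq|z|+\frac{\sigma_1^2}{2|z|}+\frac{\sigma_1^4}{4|z|^3}+\frac{3\sigma_2^2}{5|z|}. \]
\end{lemma}

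\begin{proof}
We may assume $z=1$. The heat equation and an integration in polar coordinates give
\[ 2\frac{\dd}{\dd v}\E|1+\sqrt vZ|=\E\frac1{|1+\sqrt vZ|}=\frac1{\sqrt{2\pi v}}\int_0^\pi\ee^{-\sin^2\theta/(2v)}\,\dd\theta=j\Big(\frac1{4v}\Big), \]
where $j(y)=\sqrt{2\pi y}\,\ee^{-y}I_0(y)$ and $I_0$ is the modified Bessel function. It suffices to show that $j(y)\leq\min(\frac65,1+\frac1{4y})$. Indeed, we then integrate the second bound over $v\in[0,\sigma_1^2]$ and the first over $[\sigma_1^2,\sigma^2]$.

For $y\leq1$, the inequality $I_0(y)\leq\ee^{y^2/4}$ gives $j(y)\leq\sqrt{2\pi}\,\ee^{-3/4}<\frac65$. Bessel's equation reads $j''+2j'=-j/(4y^2)$, so $\ee^{2y}j'$ is decreasing. The power series shows that $I_0'(1)<I_0(1)/2$, that is, $j'(1)<0$. Hence $j$ decreases on $[1,\infty)$, and $j\leq\frac65$ everywhere.

Since $j\to1$ and $j'\to0$ at infinity, integrating the differential equation gives $j'+2(j-1)\leq\frac3{10y}$. The function $q=j-1-\frac1{4y}$ is nonpositive on $(0,\frac54]$, and for $y\geq\frac54$ it satisfies $q'+2q\leq\frac1{4y^2}-\frac1{5y}\leq0$. So $q\leq0$ everywhere.
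\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perimeter}]
We split $|\nabla F|$ into $\langle\nabla F,N\rangle$, which produces the saving, and the nonnegative remainder $|\nabla F|-\langle\nabla F,N\rangle$. We write $\chi$ and $\chi'$ for $\chi(w)$ and $\chi'(w)$.

\medskip\noindent\emph{Step 1: coordinates.} Define $t$ and $\theta$ by $r^2=Rt$ and $a_1^2\bar a_2=r^2|a_2|\ee^{i\theta}$. Then $R,t,\theta$ are independent, $t$ is uniform on $[0,1]$, $\theta$ is a uniform angle, and $R$ is chi-squared with $4$ degrees of freedom. Let $\E_d$ denote the expectation under which $R$ is chi-squared with $d$ degrees of freedom. Put $\bar\E=\sqrt{2/\pi}\,\E$, so that $s\varphi(0)\E=\frac s2\bar\E$. Comparing densities, we have for any function $H$ of $R$
\begin{equation}\label{eq:radial}
\bar\E[R^{1/2}H]=\tfrac32\E_5[H],\qquad\bar\E[R^{-1/2}H]=\tfrac12\E_3[H],\qquad\bar\E[R^{-3/2}H]=\tfrac12\E_1[H].
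\end{equation}
Put $\Lambda=1-\ee^{-R/2}$ and $M=1-(1+\frac R2)\ee^{-R/2}$. Then $0\leq M\leq\Lambda\leq1$ and
\[ G=\frac{2\Lambda}{3R},\qquad G'=-\frac{2M}{3R^2},\qquad T^2=\tfrac49\Lambda^2R\,t^2(1-t)\cos^2\theta. \]
The formula $\E_d[R^n\ee^{-jR/2}]=(1+j)^{-d/2-n}\prod_{i=0}^{n-1}(d+2i)$ gives the following values, each within $10^{-5}$:
\begin{equation}\label{eq:moments}
\begin{array}{lll}
\E_5[\Lambda]\approx0.82322,&\E_5[\Lambda^2]\approx0.71060,&\\[2pt]
\E_3[\Lambda^2]\approx0.48534,&\E_3[\Lambda M]\approx0.31640,&\E_3[M^2]\approx0.22765,\\[2pt]
\E_1[\Lambda^4]\approx0.08289,&\E_1[\Lambda^3M]\approx0.05201,&\E_1[\Lambda^2M^2]\approx0.03578.
\end{array}
\end{equation}

\medskip\noindent\emph{Step 2: the saving.} Let $\zeta$ be bounded and Lipschitz. The random vector field $\zeta(F)N$ has an isometry-invariant law, so its mean is zero, and so is the mean of its divergence. The zeros of $a_1$ cause no trouble: one can replace $N$ by $a_1/\sqrt{r^2+\varepsilon}$ and let $\varepsilon\to0$, because $|\nabla a_1|/r$ is integrable. Letting $\zeta$ tend to $\one_{(0,\infty)}$, we obtain
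\[ K_F[\langle\nabla F,N\rangle]=-\E[\one_{F>0}\dv N]. \]
The same identity for $f$ reads $\frac s2=-\E[\one_{f>0}\dv N]$. Subtract the two, use Lemma \ref{lem:jets}, and integrate over $f=\pm sy$, with the sign of $\tau$. With $\alpha=3|\tau|/(4r^2)$ and $\beta=\chi|T|$, this gives
\[ \frac2sK_F[\langle\nabla F,N\rangle]=1-\bar\E\left[\frac1r\int_0^\beta\Big(\alpha+\frac y8\Big)\ee^{-y^2/16}\,\dd y\right]. \]
We have $\alpha|T|=\frac12\Lambda R\,t(1-t)\cos^2\theta\leq\frac R8$ and $T^2\leq\frac{16}{243}R$. Using $\ee^{-y^2/16}\geq1-y^2/16$, the inner integral is at least
\[ \alpha\beta+\frac{\beta^2}{16}\Big(1-\frac{\alpha\beta}3-\frac{\beta^2}{32}\Big)\geq\alpha\beta+\frac{\beta^2}{16}\Big(1-\frac R{22}\Big). \]
By \eqref{eq:radial},
\[ \bar\E\Big[\frac{\alpha|T|}r\Big]=\frac{\E_5[\Lambda]}{10},\qquad\bar\E\Big[\frac{T^2}{16r}\Big(1-\frac R{22}\Big)\Big]\geq\frac1{420}\Big(\E_5[\Lambda^2]-\frac5{22}\Big). \]
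Hence, by \eqref{eq:moments},
\begin{equation}\label{eq:saving}
\frac2sK_F[\langle\nabla F,N\rangle]\leq\E\big[1-0.0823\,\chi-0.00115\,\chi^2\big].
\end{equation}

\medskip\noindent\emph{Step 3: the remainder.} Condition on $a_1,a_2,w$ and on $F=0$, that is, on $f=s\chi T$. By Lemma \ref{lem:jets},
\[ \frac{\nabla F}s=z-\chi\big(\tfrac54G\bar a_1^2+\tfrac52\tau G'\bar a_2\big)a_3-\chi'T\,\nabla w,\qquad z=ma_1+\frac{\chi^2T}4\big(G\bar a_1a_2+\tau G'a_1\big), \]
where
\[ m=1-\lambda+\tfrac32\lambda t,\qquad\lambda=\chi\Lambda\in[0,1]. \]
The components $z_1,z_2$ of $z$ along $N$ and $iN$ satisfy
\[ z_1=mr+\frac{\chi^2T^2}{4r}\Big(1-\frac{tM}\Lambda\Big)\geq mr,\qquad|z_2|=\frac{\lambda^2}9\sqrt R\;t^{3/2}(1-t)\,|\sin\theta\cos\theta|. \]
Since $a_3$ and $\nabla w/s$ are independent standard planar Gaussians, $\nabla F/s$ is distributed as $z+\sigma Z$, where $\sigma^2=\sigma_1^2+\sigma_2^2$ and
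\[ \sigma_1^2=\tfrac{25}{36}\chi^2t^2\,\Sigma,\qquad\sigma_2^2=\tfrac18\chi'^2T^2,\qquad\Sigma=\Lambda^2-4(1-t)M\big(\Lambda-(1-t)M\big)\cos^2\theta. \]
Note that $0\leq\Sigma\leq\Lambda^2$, and that the average of $\Sigma$ over $\theta$ is
\[ \bar\Sigma=\Lambda^2-2(1-t)\Lambda M+2(1-t)^2M^2. \]
Bound the density of $f$ by $\varphi(0)$, and use Lemma \ref{lem:rice} together with $|z|-z_1\leq z_2^2/(2z_1)$. We get
\begin{equation}\label{eq:remainder}
\frac2sK_F\big[|\nabla F|-\langle\nabla F,N\rangle\big]\leq\bar\E\left[\frac{\sigma_1^2}{2mr}+\frac{\sigma_1^4}{4m^3r^3}+\frac{3\sigma_2^2}{5mr}+\frac{z_2^2}{2mr}\right].
\end{equation}
We bound the four terms for a fixed value of $w$, using \eqref{eq:radial} and \eqref{eq:moments}. The functions $1/m$ and $1/m^3$ are convex in $\lambda$, so the integrals over $t$ are controlled by the cases $\lambda=0$, where $m=1$, and $\lambda=1$, where $m=3t/2$.

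(i) The integral $\int_0^1t^{3/2}\bar\Sigma\,m^{-1}\dd t$ is largest at $\lambda=1$, because its values at $\lambda=1$ and $\lambda=0$ differ by $\frac2{315}(7\Lambda^2-20\Lambda M+16M^2)\geq0$. So the first term contributes at most
\[ \tfrac{25}{144}\,\chi^2\,\E_3\big[\tfrac49\Lambda^2-\tfrac{16}{45}\Lambda M+\tfrac{64}{315}M^2\big]\leq0.02596\,\chi^2. \]

(ii) The integral $\int_0^1t^{5/2}\bar\Sigma\,m^{-3}\dd t$ is at most $\frac27\Lambda^2$ at $\lambda=0$. At $\lambda=1$ it equals $\frac8{27}(2\Lambda^2-\frac83\Lambda M+\frac{32}{15}M^2)\geq\frac{28}{81}\Lambda^2$, which is larger. Since $\Sigma^2\leq\Lambda^2\Sigma$, the second term contributes at most
\[ \tfrac1{27}\big(\tfrac{25}{36}\big)^2\chi^4\,\E_1\big[2\Lambda^4-\tfrac83\Lambda^3M+\tfrac{32}{15}\Lambda^2M^2\big]\leq0.00186\,\chi^4. \]

(iii) By convexity, $\int_0^1t^{3/2}(1-t)m^{-1}\dd t\leq\frac4{35}(1+\frac59\lambda)$. Since $\lambda\leq\chi$, the third term contributes at most
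\[ \tfrac1{350}\,\E_5[\Lambda^2]\,\big(1+\tfrac59\chi\big)\chi'^2\leq0.00204\,\big(1+\tfrac59\chi\big)\chi'^2. \]

(iv) Since $m\geq\frac32\lambda t$ and $\lambda^3\leq\chi^2$, the fourth term contributes at most
\[ \tfrac1{1296}\,\chi^2\int_0^1t^{3/2}(1-t)^2\,\dd t\leq0.00004\,\chi^2. \]

\medskip\noindent\emph{Step 4: averaging over $w$.} Adding \eqref{eq:saving} and \eqref{eq:remainder} gives
\[ \frac2sK_F\big[|\nabla F|\big]\leq\E\Big[\Psi(\chi)+0.00204\,\big(1+\tfrac59\chi\big)\chi'^2\Big],\qquad\Psi(\chi)=1-0.0823\,\chi+0.0249\,\chi^2+0.0019\,\chi^4. \]
The polynomial $\Psi$ decreases on $[0,1]$, and $\Psi(1)=0.9445$. After subtracting $\Psi(1)$ the integrand is thus nonnegative, so we may bound the density of $w$ by $\varphi(0)$. The range $|w|\leq\delta$ contributes at most $\delta$, and the range $|w|\geq\delta+\frac12$ contributes nothing. In between, $\chi=1-u^2$ and $\chi'^2=16u^2$ with $u=1-2(|w|-\delta)\in(0,1)$. This range contributes at most
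\[ \varphi(0)\left(\frac{0.0823}3-\frac7{15}\cdot0.0249-\frac{187}{315}\cdot0.0019+\frac{176}{27}\cdot0.00204\right)\leq\frac{0.028}{\sqrt{2\pi}}<0.0112. \]
Since $0.9445+0.0112=0.9557$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{Choice of the kernel.} For a kernel $k$, let $\ell_k$ be the value of $K_F[|\nabla F|]$ when $f$ and $w$ in \eqref{eq:F} are independent copies of $f_\H$. We claim that $k$ can be chosen so that
\begin{equation}\label{eq:kernel}
\ell_k\leq(0.9557+2\delta)\,\frac s2.
\end{equation}
First let $k$ be the heat kernel at time $t$, normalized in $L^2$. The covariance of $f_\H$ is then a mixture of the spherical functions with eigenvalues $\mu\geq1/4$. The mixing law is proportional to $\ee^{-2t\mu}$ times the Plancherel measure, so it converges with all its moments to the point mass at $1/4$ as $t\to\infty$. The derivatives of a spherical function on the diagonal are polynomials in $\mu$. Hence the law of the $3$-jet of $f_\H$ at a point converges to that of the wave. Smooth truncations approximate the heat kernel and its derivatives in $L^2$, so the same convergence holds along a sequence of compactly supported kernels.

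Along this sequence, $(f,a_1,a_2)$ has a nondegenerate limit. The rest of the $3$-jet is therefore a linear function of $(f,a_1,a_2)$ plus an independent Gaussian vector, with convergent coefficients and covariance. By rotation invariance $f$ is independent of $(a_1,a_2)$, so
\[ \ell_k=\E\Big[\varphi(y)\,\E\big[|\nabla F|\ \big|\ f=y,\ a_1,a_2,w\big]\Big|_{y=s\chi(w)T}\Big]. \]
As a function of $(a_1,a_2)$, the correction $T$ is smooth, and it and its gradient grow at most polynomially. By dominated convergence, $\ell_k$ tends to the quantity bounded in Proposition \ref{prop:perimeter}. This proves \eqref{eq:kernel}, and we fix such a kernel.

\paragraph{A competitor on a cover.} Let $\cS$ be any closed hyperbolic surface. Surface groups are residually finite, so there is a finite cover $\pi:\cS'\to\cS$ with injectivity radius larger than $L+1$. Let $f=f_{\cS'}$, and let $w$ be the lift to $\cS'$ of an independent copy of $f_\cS$. Define $F$ by \eqref{eq:F}, and put $A=\{F>0\}$.

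Almost surely $F$ vanishes only on a null set, so lower semicontinuity gives
\[ |\partial A|\leq\liminf_{\varepsilon\to0}\frac1{2\varepsilon}\int_{\cS'}|\nabla F|\,\one_{|F|<\varepsilon}. \]
By (G3), the $3$-jet of $f$ at each point has the same law as on $\H$. By (G1), at almost every point $w$ is standard Gaussian, and $\nabla w$ is an independent centered Gaussian vector with covariance at most $s_k^2\,\mathrm{Id}$. Now $F$ does not involve $\nabla w$, and $|\nabla F|$ is convex in $\nabla w$. By Jensen's inequality, $\E[|\nabla F|\one_{|F|<\varepsilon}]$ can only increase if this covariance is raised to $s_k^2\,\mathrm{Id}$, which is its value on $\H$. Fatou's lemma then gives $\E|\partial A|\leq\ell_k|\cS'|$.

On $\{|w|\leq\delta\}$ we have $F=f$, and elsewhere $\nabla(\eta(w))=0$. So the second term of $\cost(A;\{f>0\},\eta(w))$ vanishes. Replacing $w$ by $-w$ preserves the joint law of the fields and the set $A$, and turns $\eta(w)$ into $1-\eta(w)$. Therefore
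\[ \E\big[J(\{f>0\},\eta(w))\big]\leq\E\int_{\cS'}\eta(w)\,|\nabla\one_A|=\frac12\,\E|\partial A|\leq\frac{\ell_k}2\,|\cS'|. \]
Applying Lemma \ref{lem:cover} conditionally on $w$, we conclude that $\E[J_\cS]\leq\frac12\ell_k|\cS|$ for every $\cS$.

\paragraph{Conclusion.} By Lemma \ref{lem:area} and \eqref{eq:kernel},
\[ \limsup_{g\to\infty}\ \sup_{\cS\in\mathcal M_g}h(\cS)\leq\frac{2\ell_k}{1-2\delta}\leq\frac{0.9557+2\delta}{1-2\delta}\cdot\frac1{2\sqrt2}. \]
Letting $\delta\to0$ proves the theorem. \qed

\end{document}
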